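\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SO}{SO}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQbar}{\overline{\QQ}}
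\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ind}{\mathrm{ind}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Higher Chow cycles on abelian and K3 surfaces over a fixed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Beilinson's conjectures predict that varieties over number fields carry many classes in motivic cohomology, and there are few methods of constructing them. A basic case is the group $\CH^2(X,1)$ of a smooth projective surface $X$ over a number field $K$. At each place $v$ of good reduction there is a boundary map
\[ \partial_v:\CH^2(X,1)\otimes\QQ\longrightarrow \Pic(X_v)\otimes\QQ, \]
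and the conjectures of Beilinson and Tate lead one to expect that $\bigoplus_v\partial_v$ is surjective (see \cite{Mil92,LS96}). The assertion that each single $\partial_v$ is surjective is known as the \emph{non-Archimedean Hodge-$\mathcal D$-conjecture} \cite{Sre03,Sre14}. Divisor classes coming from $X$ are boundaries for trivial reasons. The problem is to account for the new classes which appear when the Picard number jumps.

Earlier results are of two kinds. Over number fields, the constructions rely on modular units or on complex multiplication. Mildenhall \cite{Mil92} and Flach \cite{Fla92} treated the square of an elliptic curve over $\QQ$, and there are related constructions for Hilbert modular surfaces \cite{Lan00} and the Fermat quartic \cite{Ots00}. Over $p$-adic fields, Spiess \cite{Spi99} treated products of elliptic curves with good reduction, and Sreekantan \cite{Sre14} principally polarised abelian surfaces with good ordinary reduction, by deforming curves out of the special fibre. Applied to a surface over a number field, such deformation arguments give cycles over an extension which depends on $v$. One cannot simply take norms, because the contributions of the places above $v$ may cancel.

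In this paper we prove the conjecture, at almost all places of \emph{one} finite extension of the ground field, for every abelian surface and every K3 surface of Picard number at least $5$. No modularity or complex multiplication is assumed. The argument has three steps.
\begin{enumerate}
\item Find a family of surfaces, over a ring of $S$-integers, whose total space has so small a Chow group that its Noether--Lefschetz cycles are rationally trivial.
\item Restrict these relations to an integral point of the base. This gives higher Chow cycles on one surface, whose boundary at $v$ is a weighted sum of all divisor classes with given numerical invariants.
\item Arrange, using a finite amount of extra data chosen independently of $v$, that in such a sum only the term coming from a shortest vector survives.
\end{enumerate}
Step (1) uses a familiar property of universal hypersurfaces; compare \cite{Voi13,PSY17}. Higher Chow cycles in families, with boundary along Noether--Lefschetz loci, go back to Collino \cite{Col97}, Sreekantan \cite{Sre01} and Mellit \cite{Mel08}. The main work here is Step (3).

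\subsection{Main results}

Picard numbers are always geometric. We write $\NS_v(X)$ for the N\'eron--Severi group of the geometric special fibre at $v$, and $\CH^2(X,1)_{\ind}$ for the quotient of $\CH^2(X,1)$ by the decomposable classes.

\begin{introtheorem}[Theorem \ref{thm:main}]\label{A}
Let $X$ be an abelian surface, or a K3 surface of Picard number at least $5$, over a number field $k$. There is a finite extension $K/k$ such that
\[ \partial_v:\CH^2(X_K,1)\otimes\QQ\longrightarrow\NS_v(X)\otimes\QQ \]
is surjective for all but finitely many places $v$ of $K$.
\end{introtheorem}

The Picard number of such a surface jumps at infinitely many places \cite{Cha18,SSTT22,Tay}. Since $K$ does not depend on $v$, we obtain:

\begin{introtheorem}[Corollary \ref{cor:rank}]\label{B}
For $X$ and $K$ as in Theorem \ref{A}, the group $\CH^2(X_K,1)_{\ind}$ has infinite rank.
\end{introtheorem}

To our knowledge this was open even for a product of two non-isogenous elliptic curves without complex multiplication. For products, both the field and the exceptional places can be made explicit.

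\begin{introtheorem}[Theorem \ref{thm:product} and Corollary \ref{cor:rank}]\label{C}
Let $E_1,E_2$ be elliptic curves over a number field $K$ whose $3$-torsion points are $K$-rational, and let $X=E_1\times E_2$. Then $\partial_v$ maps onto $\NS_v(X)\otimes\QQ$ for every place $v\nmid3$ of good reduction, and $\CH^2(X,1)_{\ind}$ has infinite rank.
\end{introtheorem}

For generic quartic surfaces no field extension is needed to obtain infinite rank.

\begin{introtheorem}[Theorem \ref{thm:quartic}]\label{D}
Let $Y\subset\PP^3$ be a smooth quartic over a number field $k$. Suppose that $Y$ has Picard number $1$, and that the Hodge endomorphisms of its transcendental lattice are scalars. Then $\partial_v$ maps $\CH^2(Y,1)\otimes\QQ$ onto $\NS_v(Y)\otimes\QQ$ for a positive density of places $v$ of $k$, and $\CH^2(Y,1)_{\ind}$ has infinite rank.
\end{introtheorem}

We carry out Steps (1) and (2) in \S\ref{sect:families}, for the universal quartic and for the square of the Hesse pencil. Theorems \ref{C} and \ref{D} follow quickly in \S\ref{sect:explicit}. For Theorem \ref{A} we construct in \S\ref{sect:supply} finitely many smooth quartics isogenous to a given K3 surface $X$. They correspond to Kneser neighbours of one lattice at a suitable prime $\ell$, and $K$ is a field of definition for all of them. In \S\ref{sect:isolate} we take a shortest new class $\lambda$ at $v$ which is not a boundary. We show that on one of these quartics $\lambda/\ell$ is the transcendental part of a divisor class which cannot cancel against any other, and this gives a contradiction.

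These results treat one place at a time. We do not control the boundary of our cycles at the other places, so we do not prove that $\bigoplus_v\partial_v$ is surjective.

\section{Conventions}\label{sect:conv}

Number fields are subfields of $\QQbar\subset\CC$. For each finite place $v$ we fix an extension to $\QQbar$; we write $\overline{k}_v$ for its residue field and $p$ for its residue characteristic. The letter $q$ denotes a prime different from $p$. For an abelian group $A$ we put $A_\QQ=A\otimes\QQ$, $A_q=A\otimes\ZZ_q$ and $A_{(p)}=A\otimes\ZZ_{(p)}$. All surfaces are K3 or abelian.

\subsection{Lattices}

For a surface $X$ over a number field, $\NS(X)$ denotes the N\'eron--Severi group over $\QQbar$, and $T(X)$ its orthogonal complement in $H^2(X)=H^2(X(\CC),\ZZ(1))$. We use the quadratic form $Q(x)=-\tfrac12\,x\cdot x$, with bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$. Signatures refer to $Q$ unless we say otherwise.

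At a place $v$ of good reduction, specialisation and smooth proper base change give inclusions
\[ \NS(X)\subset\NS_v(X)\subset H^2(X)_q. \]
By the Kummer sequence, $\NS_v(X)_q$ is saturated in $H^2(X)_q$.

\begin{notation}
We call the elements of $\NS(X)_\QQ$ \emph{constant} classes, and write $R_v(X)$ for the orthogonal complement of $\NS(X)$ in $\NS_v(X)$.
\end{notation}

The form $Q$ is positive definite on $R_v(X)$ by the Hodge index theorem, and $R_v(X)_q$ is saturated in $T(X)_q$.

\begin{note}\label{note:pic}
For a smooth projective family of K3 surfaces over a Noetherian base, the part of the Picard scheme with a given Hilbert polynomial is finite and unramified over the base. Indeed it is of finite type \cite[Exp.~XIII]{SGA6}, proper because the family is smooth, and unramified because $H^1(\cO)=0$.
\end{note}

\begin{lemma}\label{lem:minimum}
Let $X$ be a K3 surface and $A>0$. There are only finitely many $v$ such that $R_v(X)$ contains a non-zero vector with $Q\le A$.
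\end{lemma}

\begin{proof}
Choose a smooth projective model of $X$ over a ring of $S$-integers. Such vectors have degree $0$ and bounded self-intersection, so they give points of one finite scheme over this ring. They are not constant, so these points do not lie in the closure of the generic fibre. There are finitely many such points.
\end{proof}

\subsection{Boundary maps}\label{ss:boundary}

An element of $\CH^2(X,1)$ is represented by a finite sum of pairs $(C_j,f_j)$, where $C_j\subset X$ is a curve, $f_j$ is a non-zero rational function on it, and $\sum\operatorname{div}(f_j)=0$. Let $\cX$ be a smooth projective model of $X$ over a ring $\cO$ of $S$-integers. Taking divisors on the closures of the $C_j$ defines the maps $\partial_v$, and there is an exact localisation sequence
\begin{equation}\label{eq:loc}
\CH^2(X,1)\xrightarrow{\ (\partial_v)\ }\bigoplus_{v\notin S}\Pic(X_v)\longrightarrow\CH^2(\cX).
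\end{equation}
We regard $\partial_v$ as a map $\CH^2(X,1)_\QQ\to\NS_v(X)_\QQ$, and use two standard properties.
\begin{itemize}
\item A divisor $D$ over $K$ and $a\in K^\times$ give a class $(D,a)$ with boundary $v(a)D$. Norms of such classes from finite extensions generate the decomposable subgroup. So decomposable classes have constant boundary, and every constant class defined over $K$ is a boundary.
\item If $\Gamma\in\CH^2(Y\times X)_\QQ$ is defined over $K$, with specialisation $\Gamma_v$, then $\partial_v\circ\Gamma_*=\Gamma_{v,*}\circ\partial_v$. This can be checked in $q$-adic cohomology, where $\partial_v$ is the \'etale regulator followed by the residue map.
\end{itemize}

\begin{lemma}\label{lem:rank}
If the image of $\partial_v$ contains a non-constant class for infinitely many $v$, then $\CH^2(X,1)_{\ind}$ has infinite rank.
\end{lemma}

\begin{proof}
Otherwise $\CH^2(X,1)_\QQ$ is spanned by decomposable classes and finitely many others. The latter have zero boundary at almost all $v$.
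\end{proof}

\section{Higher Chow cycles from families}\label{sect:families}

\subsection{Specialising a relation}

Let $\cO$ be a ring of $S$-integers in a number field $K$. Let $B$ be a smooth, connected, quasi-projective $\cO$-scheme, and $\cY\to B$ a smooth projective family of surfaces. We use intersection theory over $\cO$ as in \cite[\S20.1]{Ful98}.

\begin{definition}
A \emph{local divisor} on $B$ is a finite unramified morphism $i:Z\to B$ which, \'etale-locally on $Z$ and $B$, is the inclusion of an effective Cartier divisor. For a line bundle $\cL$ on $\cY_Z$ we put
\[ z(Z,\cL)=i_*\big(c_1(\cL)\cap[\cY_Z]\big)\in\CH^2(\cY)_\QQ. \]
\end{definition}

\begin{proposition}\label{prop:specialise}
Suppose that $z(Z,\cL)=0$. Let $s\in B(\cO)$, let $Y/K$ be the generic fibre of $\cY_s$, and let $Z_s=Z\times_{B,s}\Spec\cO$. Then there is $\xi\in\CH^2(Y,1)_\QQ$ such that for all $v\notin S$,
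\[ \partial_v\xi=\sum_{w\in Z_s(\overline{k}_v)}m_w\,[\cL_w], \]
where the $m_w$ are integers, and $m_w>0$ whenever $[\cL_w]$ is not constant.
\end{proposition}

\begin{proof}
As $B$ is smooth, $s$ is a regular embedding. The refined pullback $s^![Z]$ is represented by an integral combination $\sum m_w w$ of closed points of the finite $\cO$-scheme $Z_s$. At an isolated point of $Z_s$ the intersection is proper, and $m_w$ is the length of the local ring of $Z_s$, which is positive. Any other point lies in the closure of the generic fibre, so its class $[\cL_w]$ is constant.

The map $s^!$ commutes with flat pullback, Chern classes and proper pushforward \cite[Theorem 6.2, Proposition 6.3]{Ful98}. Hence the vertical cycle $\sum m_wc_1(\cL_w)$ has image $s^!z(Z,\cL)=0$ in $\CH^2(\cY_s)_\QQ$. Now apply \eqref{eq:loc}.
\end{proof}

\begin{note}\label{note:oneequation}
The schemes $Z$ below parametrise line bundles on the fibres of $\cY$, and they are locally defined by one equation, by an argument of Deligne \cite[\S1]{Del81} which we recall. Let $(A,\mathfrak m)$ be a completed strict local ring of $B$, and $A/I$ the largest quotient to which a given line bundle on the closed fibre extends. As $H^2(\cO)$ is one-dimensional, the obstruction to extending it to $A/\mathfrak mI$ is a single element $f\in I/\mathfrak mI$. The bundle extends modulo $(f)+\mathfrak mI$, so $I$ is principal by Nakayama's lemma. Thus $Z$ is a local divisor as soon as it does not dominate $B$.
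\end{note}

\subsection{The universal quartic}

\begin{proposition}\label{prop:quartic}
Let $Y\subset\PP^3_K$ be defined by a quartic form over $\cO$ which is smooth over $\cO$, with hyperplane class $h$. For each $n\in\ZZ$ there is $\xi\in\CH^2(Y,1)_\QQ$ such that for all $v\notin S$,
\[ \partial_v\xi=\sum_{\substack{D\in\NS_v(Y)\\ D\cdot h=1,\ D^2=n}}m_D\,D, \]
with $m_D\in\ZZ$, and $m_D>0$ whenever $D$ is not constant.
\end{proposition}

\begin{proof}
Let $B\subset\mathbb A^{35}_\cO$ be the scheme of smooth quartic forms and $\cY\to B$ the universal surface. Then $\cY$ is open in a vector bundle over $\PP^3_\cO$. Since $\Pic\cO$ is finite, $\CH^2(\cY)_\QQ$ is spanned by $h^2$. This class has degree $4$ on the generic fibre of $\cY\to B$. So any class which vanishes on that fibre is zero.

Let $Z\subset\Pic_{\cY/B}$ be the locus of classes of degree $1$ and square $n$. It does not dominate $B$, by the Noether--Lefschetz theorem. By Notes \ref{note:pic} and \ref{note:oneequation} it is a local divisor.

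A positive multiple of the universal class is represented by a line bundle $\cL$ on $\cY_Z$. To see this, let $\mathcal M$ be the universal twisted line bundle. For large $a$ the direct image of $\mathcal M(a)$ on $Z$ is a twisted vector bundle $\mathcal F$ of some rank $t>0$, and $\cL=\mathcal M^{\otimes t}\otimes(\det\mathcal F)^{-1}$ is untwisted.

The class $z(Z,\cL)$ vanishes on the generic fibre, hence is zero. Apply Proposition \ref{prop:specialise} and divide by $t$.
\end{proof}

\subsection{The Hesse pencil}

For elliptic curves $E_1,E_2$ over an algebraically closed field, we identify the orthogonal complement of the two fibre classes in $\NS(E_1\times E_2)$ with $\Hom(E_1,E_2)$. If $\Gamma_\varphi$ is the graph of $\varphi$, then $\varphi$ corresponds to $\tfrac12(\Gamma_\varphi-\Gamma_{-\varphi})$, and $Q(\varphi)=\deg\varphi$.

\begin{proposition}\label{prop:hesse}
Suppose that $3\in\cO^\times$, and let $E_1,E_2$ be elliptic curves over $\cO$ with rational $3$-torsion. For each $n\ge1$ and each homomorphism $\mu:E_1[3]\to E_2[3]$ there is $\xi\in\CH^2((E_1\times E_2)_K,1)_\QQ$ such that for all $v\notin S$,
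\[ \partial_v\xi=\sum_\varphi m_\varphi\,\varphi. \]
Here $\varphi$ runs over the isogenies $E_1\to E_2$ over $\overline k_v$ of degree $n$ which induce $\mu$, the $m_\varphi$ are integers, and $m_\varphi>0$ whenever $\varphi$ is not constant.
\end{proposition}

\begin{proof}
The ring $\cO$ contains the cube roots of unity. The curve
\[ \cE:\ x^3+y^3+z^3=3txyz\qquad\text{over}\qquad U=\Spec\cO[t,(t^3-1)^{-1}], \]
with origin $(1:-1:0)$, is the universal elliptic curve with a level $3$ structure of given Weil pairing. Its inversion $\iota$ exchanges $x$ and $y$. Put $B=U\times_\cO U$ and $\cY=\cE\times_\cO\cE$. A choice of level structures on the $E_i$ gives a point $s\in B(\cO)$.

The scheme $\cE$ is open in the blow-up of $\PP^2_\cO$ along the nine base points of the pencil. By the blow-up formula, $\CH^*(\cY)_\QQ$ is generated by the pullbacks, from the two factors, of the hyperplane class $h$ and the nine exceptional classes. The base points are flexes, so on $\cE$ each exceptional class equals $h/3$. Hence $1\times\iota$ acts trivially on $\CH^2(\cY)_\QQ$.

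Let $Z\to B$ be the finite unramified scheme of isogenies $\varphi$ of degree $n$ whose matrix on $3$-torsion is that of $\mu$. Homomorphisms are the same as line bundles on the product rigidified along the two axes, and a generic pair of curves is not isogenous. So $Z$ is a local divisor by Note \ref{note:oneequation}. Take $\cL=\cO(\Gamma_\varphi-\Gamma_{-\varphi})$. Then $1\times\iota$ acts on $z(Z,\cL)$ as $-1$, so this class is zero. Apply Proposition \ref{prop:specialise} and divide by $2$.
\end{proof}

\section{Two cases with an explicit ground field}\label{sect:explicit}

\subsection{Products of elliptic curves}

\begin{theorem}\label{thm:product}
Let $E_1,E_2$ be elliptic curves over $K$ with rational $3$-torsion, and let $v\nmid3$ be a place of good reduction for both. Then $\partial_v:\CH^2(E_1\times E_2,1)_\QQ\to\NS_v(E_1\times E_2)_\QQ$ is surjective.
\end{theorem}

\begin{proof}
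The Galois group acts on $\Hom_{\QQbar}(E_1,E_2)$ through a finite quotient, and trivially modulo $3$. By Minkowski's lemma it acts trivially. So all constant classes are boundaries.

Let $L=\Hom_{\overline k_v}(E_1,E_2)$, and let $F\subset L_\QQ$ be the subspace of boundaries. Suppose that $F\ne L_\QQ$, and choose $\varphi\in L\smallsetminus F$ of least degree $n$. We claim that $Q(\varphi+3\chi)>n$ for every non-zero $\chi\in L$.
\begin{itemize}
\item If $\varphi+\chi\notin F$, then $Q(\varphi+\chi)\ge n$, so $(\varphi,\chi)\ge-Q(\chi)$. Hence $Q(\varphi+3\chi)\ge n+6Q(\chi)$.
\item If $\varphi+\chi\in F$, then $\chi\notin F$, so $Q(\chi)\ge n$. The triangle inequality gives $Q(\varphi+3\chi)\ge4n$.
\end{itemize}
Thus $\varphi$ is the only isogeny of degree $n$ with its action on $3$-torsion. It is not constant, so Proposition \ref{prop:hesse} shows that a positive multiple of $\varphi$ is a boundary. This is a contradiction.
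\end{proof}

\subsection{The quartic lattice}\label{ss:lattice}

Let $\II$ be the even unimodular lattice of signature $(18,2)$, and put
\[ \Lambda=\II\oplus\ZZ e,\qquad Q(e)=2,\qquad\text{so that}\qquad\Lambda^\vee=\II\oplus\ZZ\tfrac e4. \]
Let $\delta:\Lambda^\vee\otimes\ZZ_2\to\ZZ/4$ be the map with kernel $\Lambda\otimes\ZZ_2$ and $\delta(e/4)=1$. Let $h$ be a vector orthogonal to $\Lambda$ with $h\cdot h=4$. Then
\begin{equation}\label{eq:glue}
H(\Lambda)=\{x+\tfrac j4h:\ x\in\Lambda^\vee,\ j\in\ZZ,\ j\equiv\delta(x)\bmod4\}
\end{equation}
is even and unimodular, of signature $(3,19)$ for the intersection form. For any smooth quartic $Y$, the pair $(H^2(Y),h)$ is isometric to $(H(\Lambda),h)$.

\subsection{Quartics of Picard number one}

\begin{theorem}\label{thm:quartic}
Let $Y/k$ be a smooth quartic of Picard number $1$ such that every Hodge endomorphism of $T(Y)_\QQ$ is a scalar. For a positive density of places $v$ of $k$, the group $\NS_v(Y)$ has rank $2$ and $\partial_v$ is surjective. Hence $\CH^2(Y,1)_{\ind}$ has infinite rank.
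\end{theorem}

\begin{proof}
Identify $T(Y)$ with $\Lambda$. Its Hodge group is $\SO(\Lambda_\QQ)$ by \cite{Zar83}. By the Mumford--Tate conjecture for K3 surfaces (Tankeev, Andr\'e \cite{And96}), the image $G$ of the Galois group acting on $\Lambda_2$ contains an open subgroup of $\SO(\Lambda_2)$. As $\II$ has even rank, we can choose $g\in G\cap\SO(\II_2)$ with $g\equiv1\bmod4$ which has no non-zero fixed vector in $\II_2$.

Every $g'\in G$ close enough to $g$ has the following properties. It has determinant $1$, and $1$ is a simple eigenvalue. No other eigenvalue is a root of unity, since $g'\equiv1\bmod4$. Finally, $g'$ fixes a vector of $\Lambda^\vee_2$ close to $e/4$, on which $\delta=1$. By Chebotarev's theorem, a positive density of places $v$ have a Frobenius element of this kind.

Take such a $v$, of odd residue characteristic, at which the quartic is smooth. The Tate conjecture holds for K3 surfaces over finite fields of odd characteristic \cite{MP15}. So $\NS_v(Y)$ has rank $2$, and $\NS_v(Y)_2$ is the full lattice of Frobenius invariants in $H^2(Y)_2$. By \eqref{eq:glue} this contains a class of odd degree. Hence so does $\NS_v(Y)$, and we can find $D\in\NS_v(Y)$ with $D\cdot h=1$. It is not constant.

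If $D'$ has the same degree and square as $D$, then $D'-h/4=\pm(D-h/4)$. The minus sign would give $D+D'=h/2$, which is impossible. So the sum in Proposition \ref{prop:quartic} has one term, and $D$ is a boundary. So is $h$. The last assertion follows from Lemma \ref{lem:rank}.
\end{proof}

\begin{remark}
The family of smooth quartics has large monodromy. So by Hilbert irreducibility, as in \cite{Ter85}, the hypotheses hold for all quartic forms over $k$ outside a thin set.
\end{remark}

\section{A finite supply of quartics}\label{sect:supply}

In this section $X$ is a K3 surface over a number field, of Picard number $\rho\ge5$. Nothing here depends on a place $v$.

\subsection{Embedding the transcendental lattice}

The space $T=T(X)_\QQ$ has signature $(20-\rho,2)$ and dimension at most $17$. By the Hasse--Minkowski theorem there is an isometric embedding $T\subset\II_\QQ$, since the codimension is at least $3$. We fix one.

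\begin{notation}
Let $W$ be the orthogonal complement of $T$ in $\Lambda_\QQ$. It is positive definite of dimension $r=\rho-1\ge4$, and it contains $e$. We write $x=x_T+x_W$ for the corresponding decomposition of a vector, and put
\[ M=\Lambda\cap W,\qquad d=[M^\vee:M],\qquad P=\{x_T:x\in\Lambda^\vee\}. \]
\end{notation}

As $\II$ is unimodular, $P$ is the dual of $T\cap\II$, and $P/(T\cap\II)$ has order $d/4$. For $\lambda\in P$ the set
\begin{equation}\label{eq:coset}
c(\lambda)=\{\kappa\in W:\ \lambda+\kappa\in\Lambda^\vee,\ \delta(\lambda+\kappa)=1\}
\end{equation}
is a coset of $M$ in $M^\vee$; it is non-empty because $e/4\in W$. It does not contain $0$, and it depends only on $\lambda$ modulo $T\cap\II$. Let $\cC$ be the finite set of these cosets.

\subsection{The auxiliary prime}

We need the following classical estimate, which goes back to Kloosterman and Tartakowsky.

\begin{proposition}\label{prop:count}
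Let $M$ be a positive definite lattice of rank $r\ge4$, and let $\kappa_0\in M_\QQ$ be non-zero. There is an integer $N\ge1$ such that, for every $\varepsilon>0$ and all sufficiently large $n\in Q(\kappa_0)+N\ZZ$,
\[ \#\{\kappa\in\kappa_0+M:\ Q(\kappa)=n\}\gg_\varepsilon n^{r/2-1-\varepsilon}. \]
\end{proposition}

\begin{proof}
By Siegel's formula for lattice cosets (see \cite{Shi04}), the left side is the sum of two terms. One is a Fourier coefficient of a cusp form of weight $r/2$. It is $O(n^{r/4})$ by Hecke's bound, and $O(n^{1/2+\varepsilon})$ for $r=4$ by the Ramanujan bound in weight $2$. The other is a positive constant times $n^{r/2-1}\prod_q\beta_q(n)$, where $\beta_q(n)$ is the local density and the product is over all primes.

Consider first the finitely many $q$ which divide $2$, the discriminant of $M$, or the denominator of $\kappa_0$. Since $Q$ is a submersion at $\kappa_0$, the density $\beta_q(n)$ is bounded below for $n$ in a $q$-adic neighbourhood of $Q(\kappa_0)$. This determines $N$. At the other primes, counting non-singular solutions modulo $q$ gives $\beta_q(n)\ge1-q^{-2}$ if $q\nmid n$, and $\beta_q(n)\ge1-q^{-1}$ if $q\mid n$. So the product is $\gg_\varepsilon n^{-\varepsilon}$.
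\end{proof}

\begin{lemma}\label{lem:prime}
There are a constant $C\ge1$ and a prime $\ell\equiv1\bmod4$, not dividing $d$, with the following property. For every $c\in\cC$ and every $a\in\ZZ_\ell$ there is $\kappa\in c$ such that
\begin{enumerate}
\item[(i)] $Q(\kappa)\equiv a\bmod\ell^2\ZZ_\ell$;
\item[(ii)] $Q(\kappa)\le C\ell^2$;
\item[(iii)] $(\kappa,y)\notin\ell\ZZ_\ell$ for every non-zero $y\in M^\vee$ with $Q(y)\le4C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\kappa_c\in c$ for each $c\in\cC$. Let $N$ be as in Proposition \ref{prop:count} for all the $\kappa_c$, and put $C=N+1$. Let $\ell\nmid dN$ be a large prime. The implied constants below are independent of $\ell$ and $a$.

By the Chinese remainder theorem there is $n\in Q(\kappa_c)+N\ZZ$ with $n\equiv a\bmod\ell^2\ZZ_\ell$ and $\ell^2\le n\le C\ell^2$. There are $\gg\ell^{r-2-\varepsilon}$ vectors $\kappa\in c$ with $Q(\kappa)=n$, and they satisfy (i) and (ii).

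Fix one of the finitely many $y$ in (iii). If (iii) fails for $\kappa$ and $y$, then $(\kappa,y)\in\frac\ell d\ZZ$. Since $|(\kappa,y)|\ll\ell$, there are $O(1)$ possible values of $(\kappa,y)$. Given this value, $\kappa$ is determined by its projection to $y^\perp$. The projection lies in a fixed lattice of rank $r-1$, and has a prescribed norm $\ll\ell^2$. There are $\ll\ell^{r-3+\varepsilon}$ such vectors: fix $r-3$ coordinates in an orthogonal basis, and use the divisor bound for binary forms. So for large $\ell$ some $\kappa$ satisfies (iii).
\end{proof}

We fix $C$ and $\ell$ from now on.

\subsection{Neighbours}

The lattice $\Lambda_\ell$ is unimodular and equals $P_\ell\oplus M_\ell$. The following construction is due to Kneser \cite{Kne57}.

\begin{definition}
Let $u\in\Lambda_\ell\smallsetminus\ell\Lambda_\ell$ with $Q(u)\in\ell^2\ZZ_\ell$. The \emph{neighbour} $\Lambda(u)$ is the lattice in $\Lambda_\QQ$ which agrees with $\Lambda$ at all primes other than $\ell$, and satisfies
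\begin{equation}\label{eq:neighbour}
\Lambda(u)_\ell=\{x\in\Lambda_\ell:\ (x,u)\in\ell\ZZ_\ell\}+\ZZ\,\tfrac u\ell.
\end{equation}
We call it \emph{admissible} if $Q(y)>1$ for every non-zero $y\in\Lambda(u)^\vee\cap W$.
\end{definition}

A neighbour $\Lambda'$ is even, and unimodular at $\ell$. So \eqref{eq:glue} defines an even unimodular lattice $H(\Lambda')$. There are finitely many neighbours, since they lie between $\ell\Lambda$ and $\ell^{-1}\Lambda$. We give $H(\Lambda')$ the Hodge structure which extends that of $T$ and for which $W\oplus\QQ h$ consists of Hodge classes.

\subsection{Geometric realisation}

We use the theorem of Buskin \cite{Bus19} and Huybrechts \cite{Huy19}, extending work of Mukai and Nikulin: \emph{every Hodge isometry between the rational second cohomology groups of two complex projective K3 surfaces is induced by an algebraic cycle with rational coefficients.}

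\begin{proposition}\label{prop:realise}
For each admissible neighbour $\Lambda'$ there exist
\begin{itemize}
\item a smooth quartic $Y$ over $\QQbar$, with a Hodge isometry $H^2(Y)\cong H(\Lambda')$ under which $h$ is the hyperplane class;
\item a cycle $\Gamma\in\CH^2(Y\times X_{\QQbar})_\QQ$ such that $\Gamma_*:H^2(Y)_\QQ\to H^2(X)_\QQ$ is the identity on $T$ and zero on $\NS(Y)_\QQ=W\oplus\QQ h$.
\end{itemize}
\end{proposition}

\begin{proof}
By surjectivity of the period map, $H(\Lambda')$ is the cohomology of a complex K3 surface $Y$. Using the Weyl group and a sign, we may assume that $h$ is nef. By Saint-Donat \cite{SD74}, $h$ embeds $Y$ as a smooth quartic unless there is $D\in\NS(Y)$ with
\[ (D^2,D\cdot h)\in\{(-2,0),\ (0,1),\ (0,2)\}. \]
For such a $D$, the vector $D-\frac{D\cdot h}4h$ lies in $\Lambda'^\vee\cap W$ and has $Q=1$, $\frac18$ or $\frac12$ respectively. Admissibility excludes this.

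By Witt's theorem the identity of $T$ extends to a Hodge isometry $H^2(Y)_\QQ\to H^2(X)_\QQ$, which is algebraic. Subtracting products of divisors, we obtain $\Gamma$ over $\CC$.

Finally, spread out $Y$ and $\Gamma$ over a smooth connected $\QQbar$-variety, and specialise at a $\QQbar$-point. Parallel transport preserves the lattice, the class $h$ and the class of $\Gamma$. It also preserves the Hodge structure, because $H^{2,0}(Y)$ is the image of $H^{2,0}(X)$ under the transpose of $\Gamma$.
\end{proof}

\begin{notation}\label{not:field}
Choose $(Y,\Gamma)$ for each admissible neighbour. Let $K$ be a number field over which $X$, divisors generating $\NS(X)$, and all these $Y\subset\PP^3$ and $\Gamma$ are defined. Let $S$ be a finite set of places of $K$ such that, for $v\notin S$,
\begin{itemize}
\item $X$ has good reduction at $v$, and each quartic form is integral and smooth at $v$;
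\item $p$ is prime to $\ell d$ and to the denominators of the cycles $\Gamma$.
\end{itemize}
\end{notation}

\section{Isolating a divisor class}\label{sect:isolate}

We keep the notation of \S\ref{sect:supply}, and let $v\notin S$. Put $R=R_v(X)$, so that $R_\QQ\subset T\otimes\QQ_q$ for each $q\ne p$.

\subsection{Divisors on the reductions}

\begin{definition}
Let $L_v=\{\lambda\in R_{(p)}:\ \lambda\in P_q\text{ for all }q\ne p\}$.
\end{definition}

Choose an integer $b\ge1$ with $bP\subset T(X)$ and $bT(X)\subset P$. Since $R_q$ is saturated in $T(X)_q$, we have $bR\subset L_v$ and $bL_v\subset R$. So $L_v$ is a lattice in $R_\QQ$. As $b$ is independent of $v$, Lemma \ref{lem:minimum} allows us to enlarge $S$ so that
\begin{equation}\label{eq:large}
Q(\lambda)>C\ell^2\qquad\text{for all }v\notin S\text{ and all non-zero }\lambda\in L_v.
\end{equation}

\begin{lemma}\label{lem:NS}
Let $\Lambda'$ be an admissible neighbour, with quartic $Y$ and cycle $\Gamma$. Then $\Gamma_v$ identifies $R_v(Y)_\QQ$ isometrically with $R_\QQ$. The classes of degree $1$ in $\NS_v(Y)$ are the vectors $x+h/4$ with $x$ in
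\[ \Sigma(\Lambda')=\{x\in R_{(p)}\oplus M_{(p)}:\ x\in\Lambda'^\vee_q\text{ for all }q\ne p,\ \delta(x)=1\}, \]
and $\Gamma_{v,*}(x+h/4)=x_T$.
\end{lemma}

\begin{proof}
The cycle $\Gamma_v$ and its transpose have $p$-integral coefficients, and both induce the identity on $T\otimes\QQ_q$. So they give inverse isometries between $R_v(Y)_{(p)}$ and $R_{(p)}$. The lattice $\NS(Y)_{(p)}=M_{(p)}\oplus\ZZ_{(p)}h$ is unimodular, hence an orthogonal summand. Thus
\[ \NS_v(Y)_{(p)}=R_{(p)}\oplus M_{(p)}\oplus\ZZ_{(p)}h. \]
By saturation, an element of this group lies in $\NS_v(Y)$ if and only if it lies in $H(\Lambda')_q$ for all $q\ne p$. The result follows from \eqref{eq:glue}.
\end{proof}

\subsection{The shortest-vector argument}

\begin{proposition}\label{prop:isolate}
Let $F\subsetneq R_\QQ$ be a subspace, and let $\lambda\in L_v\smallsetminus F$ have $Q(\lambda)$ minimal. There are an admissible neighbour $\Lambda'$ and a vector $x_0\in\Sigma(\Lambda')$ such that
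\begin{enumerate}
\item $(x_0)_T=\lambda/\ell$;
\item if $x\in\Sigma(\Lambda')$ satisfies $Q(x)=Q(x_0)$ and $x_T\notin F$, then $x=x_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of the neighbour.} By minimality $\lambda/\ell\notin L_v$, so $\lambda\notin\ell P_\ell$. The group $P/(T\cap\II)$ has order prime to $p$. So $\lambda$ has a class in this group, and \eqref{eq:coset} attaches to it a coset $c\in\cC$. Choose $\kappa\in c$ as in Lemma \ref{lem:prime}, with $a=-Q(\lambda)$, and put $u=\lambda+\kappa$.

Then $u\in R_{(p)}\oplus M_{(p)}$, we have $u\in\Lambda^\vee_q$ for all $q\ne p$, and $\delta(u)=1$. Moreover $u\notin\ell\Lambda_\ell$ and $Q(u)\in\ell^2\ZZ_\ell$. We take
\[ \Lambda'=\Lambda(u),\qquad x_0=u/\ell. \]
As $\ell\equiv1\bmod4$, we have $\delta(x_0)=1$.

\emph{Admissibility.} Let $y\in\Lambda'^\vee\cap W$. At $\ell$, write $y=y'+ju/\ell$ as in \eqref{eq:neighbour}. Taking $T$-components gives $j\lambda/\ell\in P_\ell$, so $\ell\mid j$. Hence $y\in\Lambda^\vee\cap W\subset M^\vee$, and $(y,\kappa)=(y,u)\in\ell\ZZ_\ell$. By Lemma \ref{lem:prime}(iii),
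\begin{equation}\label{eq:noshort}
Q(y)>4C\qquad\text{for every non-zero }y\in\Lambda'^\vee\cap W.
\end{equation}
In particular $\Lambda'$ is admissible, $x_0\in\Sigma(\Lambda')$, and (1) holds.

\emph{The $T$-component.} Let $x$ be as in (2), and put $w=\ell x_T$. By \eqref{eq:neighbour} we can write
\[ w=j\lambda+\ell\lambda',\qquad\lambda'\in L_v,\quad j\in\ZZ,\quad|j|<\ell/2. \]
Since $W$ is positive definite, Lemma \ref{lem:prime}(ii) gives
\begin{equation}\label{eq:upper}
Q(w)\le\ell^2Q(x_0)\le Q(\lambda)+C\ell^2.
\end{equation}

Suppose that $\lambda'\notin F$. Then $Q(\lambda')\ge Q(\lambda)$, and the triangle inequality gives
\[ Q(w)\ge(\ell-|j|)^2Q(\lambda)\ge4Q(\lambda). \]
This contradicts \eqref{eq:upper} and \eqref{eq:large}. So $\lambda'\in F$, and $j\ne0$ because $w\notin F$.

Now $\lambda\pm\lambda'\notin F$, so minimality gives $|(\lambda,\lambda')|\le Q(\lambda')$. Therefore
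\[ Q(w)=j^2Q(\lambda)+j\ell\,(\lambda,\lambda')+\ell^2Q(\lambda')\ge j^2Q(\lambda)+\tfrac12\ell^2Q(\lambda'). \]
By \eqref{eq:upper} and \eqref{eq:large} this forces $j=\pm1$ and $\lambda'=0$. Thus $x_T=\pm\lambda/\ell$.

\emph{The $W$-component.} It follows that $Q(x_W)=Q(\kappa/\ell)\le C$. The vector $x\mp x_0$ lies in $\Lambda'^\vee\cap W$, and it has $Q\le4C$ by the triangle inequality. By \eqref{eq:noshort} it is zero. Finally $\delta(-x_0)=-1\ne1$ in $\ZZ/4$, so $x=x_0$.
\end{proof}

\begin{remark}
The last line explains the choice of quartics. Any form of the method must distinguish a primitive class from its negative. For K3 surfaces of degree $2$ the covering involution exchanges the two, and the analogue of the sum in Proposition \ref{prop:quartic} is constant.
\end{remark}

\subsection{Proof of the main theorems}

\begin{theorem}\label{thm:main}
Let $X$ be an abelian surface, or a K3 surface of Picard number at least $5$, over a number field $k$. There is a finite extension $K/k$ such that $\partial_v:\CH^2(X_K,1)_\QQ\to\NS_v(X)_\QQ$ is surjective for all but finitely many places $v$ of $K$.
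\end{theorem}

\begin{proof}
Suppose first that $X$ is a K3 surface. Take $K\supset k$ and $S$ as in Notation \ref{not:field} and \eqref{eq:large}, and let $v\notin S$. All constant classes are boundaries. Let $F\subset R_\QQ$ be the subspace of boundaries, and suppose that $F\ne R_\QQ$.

Choose $\lambda$, $\Lambda'$ and $x_0$ as in Proposition \ref{prop:isolate}. The quartic $Y$ and the cycle $\Gamma$ attached to $\Lambda'$ are defined over $K$. Let $\xi\in\CH^2(Y,1)_\QQ$ be given by Proposition \ref{prop:quartic} with $n=(x_0+h/4)^2$. By Lemma \ref{lem:NS},
\[ \partial_v(\Gamma_*\xi)=\sum_{\substack{x\in\Sigma(\Lambda')\\Q(x)=Q(x_0)}}m_x\,x_T\ \equiv\ \frac{m_{x_0}}\ell\,\lambda\pmod F. \]
The left side lies in $F$. Also $m_{x_0}>0$, since $x_0+h/4$ is not constant. Hence $\lambda\in F$, a contradiction.

Now let $X$ be an abelian surface, and $X'$ its Kummer surface, which has Picard number at least $17$. The double cover gives a correspondence inducing an isomorphism $T(X')_\QQ\cong T(X)_\QQ$, whose inverse is half its transpose. So it induces $R_v(X')_\QQ\cong R_v(X)_\QQ$ at all places of good reduction for both surfaces. Choose $K$ which works for $X'$ and over which divisors generating $\NS(X)$ are defined. The result follows from \S\ref{ss:boundary}.
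\end{proof}

\begin{corollary}\label{cor:rank}
In the situation of Theorem \ref{thm:main} or Theorem \ref{thm:product}, the group $\CH^2(X_K,1)_{\ind}$ has infinite rank, where $X=E_1\times E_2$ in the second case.
\end{corollary}

\begin{proof}
For every K3 surface over a number field there are infinitely many places $v$ with $R_v\ne0$. This is \cite[Theorem 1.1]{Tay}, extending \cite{SSTT22}. Passing to the Kummer surface gives the same for abelian surfaces. Now apply Lemma \ref{lem:rank}.
\end{proof}

\section{Appendix: the lattices used in the proof}

The table lists the objects in the proof of Theorem \ref{thm:main} in the order in which they are chosen. Those above the middle line depend only on $X$. The vector $u$ depends on $v$, but the neighbour $\Lambda(u)$ belongs to a finite set fixed beforehand. This is why a single field $K$ suffices.

\begin{center}
\renewcommand{\arraystretch}{1.2}
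\begin{tabular}{c|l|l}
Notation & Meaning & Definition\\ \hline
$\Lambda$ & primitive cohomology of a quartic & \S\ref{ss:lattice}\\
$T,\ W$ & transcendental space of $X$, and its complement in $\Lambda_\QQ$ & \S\ref{sect:supply}\\
$P,\ M$ & projection of $\Lambda^\vee$ to $T$, and $\Lambda\cap W$ & \S\ref{sect:supply}\\
$C,\ \ell$ & auxiliary constant and prime & Lemma \ref{lem:prime}\\
$Y,\ \Gamma$ & quartics and cycles for the admissible neighbours & Proposition \ref{prop:realise}\\
$K$ & common field of definition & Notation \ref{not:field}\\ \hline
$R_v(X),\ L_v$ & new classes at $v$, and a commensurable lattice & \S\ref{sect:conv}, \S\ref{sect:isolate}\\
$u=\lambda+\kappa$ & vector selecting the neighbour used at $v$ & Proposition \ref{prop:isolate}
\end{tabular}
\end{center}

\end{document}
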